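# Strong mixing does not imply the Bernoulli property, unless the rate is exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ornstein asked whether every stationary sequence which is strongly mixing in the sense of Rosenblatt is isomorphic to a Bernoulli shift. We show that the answer is negative, and we determine the mixing rates for which it becomes positive. For every subexponential rate, there is a finite-valued stationary sequence which is $\rho$-mixing at that rate and is not even loosely Bernoulli. Conversely, a stationary sequence whose strong mixing coefficients are exponentially small along a subsequence is Bernoulli.

*MSC:* 60G10; 37A25; 37A35; 28D05

*Keywords:* Stationary process; Strong mixing; Maximal correlation; Bernoulli shift; Loosely Bernoulli process

## 1. Introduction

Let $X=(X_t)_{t\in\mathbb Z}$ be a strictly stationary sequence with values in a standard Borel space. The shift on its trajectories is a dynamical system. We call $X$ *Bernoulli* if this system is isomorphic to the one defined by an i.i.d. sequence. We write $X_i^j=(X_i,\dots,X_j)$, and $\mathcal P=\sigma(X_t:t\le0)$ for the past. The symbols $\mathcal L$, $H$ and $I$ denote law, entropy and mutual information. Logarithms are natural.

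Probability theory and ergodic theory measure the influence of the past on the future in different ways. We recall the two that we shall compare.

*Strong mixing*

For $n\ge1$, let
$$\alpha(n)=\sup|\mathbb P(A\cap B)-\mathbb P(A)\mathbb P(B)|,\qquad \rho(n)=\sup\|\mathbb E(g|\mathcal P)\|_2 .$$
The first supremum is over $A\in\mathcal P$ and $B\in\sigma(X_t:t\ge n)$. The second is over centered functions $g$ of $(X_t)_{t\ge n}$ with $\|g\|_2\le1$. The sequence is *strongly mixing* (Rosenblatt [17]) if $\alpha(n)\to0$, and *$\rho$-mixing* if $\rho(n)\to0$. One has $4\alpha(n)\le\rho(n)$. These are standard hypotheses for the central limit theorem and the invariance principle, see [3].

*Very weak Bernoulli and loosely Bernoulli sequences*

For two words $x,y$ of length $n$, let $d(x,y)$ be the proportion of places where they differ. Let $f(x,y)=1-l/n$, where $l$ is the greatest length of a common subsequence. Both are metrics, and $f\le d$. For two laws on words, $\bar d$ and $\bar f$ denote the smallest expectations of $d$ and $f$ over all couplings.

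A finite-valued ergodic sequence is *very weak Bernoulli* if
$$\inf_n\ \mathbb E\,\bar d\big(\mathcal L(X_1^n|\mathcal P),\mathcal L(X_1^n)\big)=0. \tag{1}$$
This holds if and only if $X$ is Bernoulli [14, 16]. The sequence is *loosely Bernoulli* (Feldman [7]) if (1) holds with $\bar f$ in place of $\bar d$. This weaker property depends only on the dynamical system, and it passes to factors and to induced transformations [15].

*Ornstein's question*

Friedman and Ornstein [9] proved that absolute regularity, also called the weak Bernoulli condition, implies the Bernoulli property. In the 1970s, Ornstein asked whether strong mixing is enough. The problem is listed as open in Bradley's survey [3], even under $\rho$-mixing. That survey also records a positive result of Martin for two-valued sequences which mix sufficiently fast.

It is known that a Bernoulli sequence need not be strongly mixing [18], and that a $\rho$-mixing sequence need not be absolutely regular [2]. Strong mixing implies the Kolmogorov property, and Kolmogorov systems which are not Bernoulli were given by Ornstein [13], Feldman [7] and Kalikow [10]. For smooth systems, Dolgopyat, Kanigowski and Rodriguez Hertz [5] proved that exponential decay of correlations implies the Bernoulli property, while polynomial decay does not [4]. These last results concern smooth observables, whereas $\alpha(n)$ involves all events of the past and of the future.

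Our purpose is to answer Ornstein's question. Our construction shares a feature with one used by Durieu and Volný [6] to separate criteria for the invariance principle. They superpose countably many layers, each attached to an almost invariant set. The weight of a layer and its time scale can be chosen independently, so two criteria which depend differently on these parameters can be separated.

Our layers are also almost invariant, and each has a weight and an independent time scale. The mixing rate will depend on the time scales, and the failure of the Bernoulli property will not. However, we cannot place the layers on disjoint sets as in [6]. The high layers would then change few coordinates, and $\bar d$ would not notice them. Instead, each layer is encoded in the one below it, in the manner of concatenated codes [8].

The results are stated in Section 2. Section 3 contains three lemmas, Section 4 studies a model with free parameters, and Section 5 completes the proofs.

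## 2. Main results

We first describe the obstacle that a counterexample has to avoid.

**Remark 1.** *For the record of steps and colours of a simple random walk on $\mathbb Z$ in an i.i.d. scenery, which is the example of [10], one has $\alpha(n)=1/4$ for all $n$.*

**Proof.** By recurrence, the past determines the scenery seen from the walker at time $0$, and $(X_t)_{t\ge n}$ determines the scenery seen at time $n$. These differ by a shift of at most $n$. It suffices to test both against a set of sceneries of measure $1/2$ which is nearly invariant under such shifts (Lemma 1 of [6]). □

So the slowly varying information must not be readable from both sides of a gap. In our example, it is randomized just before each time that it is displayed.

Call a positive sequence $(r(n))_{n\ge1}$ *subexponential* if $\liminf n^{-1}\ln r(n)\ge0$. An example is $r(n)=\exp(-n/\ln(n+1))$.

**Theorem.** *Let $r$ be a subexponential sequence.*

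(i) *There is a finite-valued stationary sequence which satisfies $\rho(n)\le r(n)$ for all $n\ge1$ and is not loosely Bernoulli. In particular, it is not Bernoulli.*

(ii) *There is a $\{0,1\}$-valued stationary sequence which satisfies $\rho(n)\le r(n)$ for all large $n$ and is not loosely Bernoulli.*

*In the other direction:*

(iii) *Every stationary sequence with $\liminf n^{-1}\ln\alpha(n)<0$ is Bernoulli.*

**Corollary 1.** *Let $r$ be a positive sequence. The condition $\alpha(n)\le r(n)$, $n\geq 1$, implies the Bernoulli property if and only if $\liminf n^{-1}\ln r(n)<0$. The same holds with $\rho$ in place of $\alpha$.*

We do not decide the variant of the question for the interlaced coefficient $\rho^*$ of [3].

## 3. Preliminary

Let $\mathbf F$ be the free group on nine generators $a_1,\dots,a_7,b_0,b_1$. The letters $a_i^{\pm1}$ will carry noise, and the letters $b_0,b_1$ will carry messages. If $\Gamma$ is a quotient of $\mathbf F$, words act on it by right multiplication. A *path* in $\Gamma$ is a sequence in which each term is obtained from the preceding one by one of the $18$ letters.

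**Lemma 1.** *There are arbitrarily large finite quotients $\Gamma$ of $\mathbf F$ such that:*

(a) *no nontrivial element of $\mathbf F$ of length less than $\frac15\ln|\Gamma|$ is trivial in $\Gamma$;*

(b) *the operator $Q\varphi(x)=\frac1{14}\sum_{i=1}^7\big(\varphi(xa_i)+\varphi(xa_i^{-1})\big)$ has norm at most $7/8$ on the centered functions of $\ell^2(\Gamma)$.*

**Proof.** We use the graphs of Lubotzky, Phillips and Sarnak [11]. For every large prime $q\equiv1\pmod{68}$, the group $\Gamma=PSL_2(\mathbb Z/q\mathbb Z)$ has an $18$-regular Cayley graph, defined by nine elements and their inverses, with the following properties. Its girth is at least $2\log_{17}q$, and its adjacency operator has norm at most $2\sqrt{17}$ on centered functions.

Since $|\Gamma|\le q^3$, (a) follows. Removing the four letters $b_0^{\pm1},b_1^{\pm1}$ changes the norm by at most $4$, and $(2\sqrt{17}+4)/14<7/8$. □

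Next we label $\Gamma$ so that two short paths can share many labels only by sharing vertices. The proof is the usual random coding argument.

**Lemma 2.** *Let $m$, $L$ and $1/\delta$ be positive integers, and put $\ell=2000m/\delta$. Suppose that $|\Gamma|\le e^{200mL}$. There is a map $\Phi:\Gamma\to\{b_0,b_1\}^\ell$ with the following property.*

*Let $(x_i)$ and $(x'_j)$ be paths with at most $4mL$ steps, and let $i_1<\dots<i_R$ and $j_1<\dots<j_R$. If the vertices $x_{i_s}$ are distinct and*
$$x_{i_s}\ne x'_{j_s},\qquad \Phi(x_{i_s})=\Phi(x'_{j_s})\qquad(1\le s\le R),$$
*then $R<\delta L$.*

**Proof.** By extending the paths, we may assume that they have exactly $4mL$ steps. Choose the values of $\Phi$ independently and uniformly.

Fix two paths and indices with $R\ge\delta L$, such that the $x_{i_s}$ are distinct and $x_{i_s}\ne x'_{j_s}$. The graph formed by the edges $\{x_{i_s},x'_{j_s}\}$ has at least $R$ vertices, and each of its components has at least two. So it contains a forest with at least $R/2$ edges. The probability that $\Phi$ is constant on every edge is therefore at most $2^{-\ell R/2}\le2^{-1000mL}$.

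The number of choices for the paths and the two sets of indices is at most
$$\big(|\Gamma|\,18^{4mL}\,2^{4mL+1}\big)^2\le e^{431mL}<2^{1000mL}.$$
Hence some $\Phi$ has the required property. □

The last lemma is a form of the extremality property of Ornstein's theory (compare [15]). We include its proof.

**Lemma 3.** *Let $X$ be loosely Bernoulli and let $n_K\to\infty$. Let $U_K$ be finite-valued random variables, defined on the same space as $X$, with $H(U_K)/n_K\to0$. Then two copies $(U_K,X_1^{n_K})$ and $(U'_K,{X'}_1^{n_K})$ can be coupled so that $U_K$ and $U'_K$ are independent and*
$$\mathbb E f\big(X_1^{n_K},{X'}_1^{n_K}\big)\to0 .$$

**Proof.** Fix $\gamma>0$. Choose $p$ such that $\mathbb E\bar f(\mathcal L(X_1^p|\mathcal P),\mu)<\gamma$, where $\mu=\mathcal L(X_1^p)$. Write $U=U_K$, $n=n_K$ and $s=\lfloor n/p\rfloor$. Put $W_i=X_{(i-1)p+1}^{ip}$ and $\mathcal P_i=\sigma(X_t:t\le(i-1)p)$.

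By the chain rule, $\sum_{i\le s}I(U;W_i|\mathcal P_i)\le H(U)$. Since $\bar f$ is bounded by the total variation distance, the Pinsker and Jensen inequalities give
$$\frac1s\sum_{i=1}^s\mathbb E\,\bar f\big(\mathcal L(W_i|\mathcal P_i,U),\mu\big)\le\gamma+\sqrt{H(U)/2s}.$$

Using fresh randomness for each $i$, construct $W_i^*$ from $(\mathcal P_i,U,W_i)$ so that, given $(\mathcal P_i,U)$, the pair $(W_i,W_i^*)$ is an optimal coupling of these two laws. Given $(\mathcal P_i,U,W_1^*,\dots,W_{i-1}^*)$, the word $W_i^*$ has law $\mu$. Concatenate the $W_i^*$ and pad the result with a fixed letter. We obtain a word $X^*$ of length $n$, independent of $U$, such that
$$\mathbb Ef(X_1^n,X^*)\le\gamma+\sqrt{H(U)/2s}+p/n .$$

The right-hand side thus bounds $\mathbb E\bar f(\mathcal L(X_1^n|U),\mathcal L(X^*))$. Now draw $U$ and $U'$ independently, and couple the two conditional laws optimally. By the triangle inequality, the expected distance is at most $2\gamma+o(1)$. Since $\gamma$ is arbitrary, the lemma follows. □

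## 4. General approach

The model consists of layers $k=0,1,2,\dots$. Layer $k$ is a slow random walk on a group $\Gamma_k$. When its clock rings, it makes $m_k$ additional random steps and then sends the label of its position to layer $k-1$. That layer follows the label as a piece of its own path. Only the labels of layer $0$ are observed.

### 4.1. The model

*Parameters.* The tolerances $\delta_k$ and the weights $\varepsilon_k$ are fixed once and for all:
$$\delta_k=2^{-k-6},\qquad \varepsilon_0=1,\qquad \varepsilon_{k+1}=\varepsilon_k\delta_{k+1}/2000 .$$
The free parameters are integers $m_k$, subject only to
$$(7/8)^{m_k}\le\delta_k/32. \tag{2}$$
They determine the time scales $N_k$ and the lengths $\ell_k$ of the labels:
$$N_0=1,\qquad N_k=m_k/\varepsilon_k\quad(k\ge1),\qquad \ell_k=2000m_k/\delta_k\quad(k\geq 0).$$
These are integers. For all $k$, we have $\varepsilon_kN_k\le m_k$ and $\ell_{k+1}/N_{k+1}=\varepsilon_k$.

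*Noise.* For $k\ge0$ and $t\in\mathbb Z$, let $c_t^k$ and $e_t^k$ be independent $\{0,1\}$-valued variables with means $1/N_k$ and $\varepsilon_k$. We call $t$ a *$k$-ring* if $c_t^k=1$. Let $\xi_t^k$ be a word of $e_t^k+m_kc_t^k$ letters, chosen independently and uniformly among the $a_i^{\pm1}$. The triples $(c_t^k,e_t^k,\xi_t^k)$ are independent, and we refer to them as the noise.

The number of steps made by layer $k$ at time $t$ will be
$$\lambda_t^k=e_t^k+m_kc_t^k+\ell_{k+1}c_t^{k+1}.$$
Note that
$$\mathbb E\lambda_t^k=2\varepsilon_k+m_k/N_k\le3m_k/N_k .$$

*Groups.* Given a time $t=t_0$, let $t_1<t_2<\cdots$ be the $k$-rings after $t$. For an integer $L$, consider the conditions
$$\sum_{t<u\le t_L}\lambda_u^k\le4m_kL, \tag{3}$$
$$\sum_{t<u\le t_s}c_u^{k+1}\ge\frac{N_k}{N_{k+1}}(s-\delta_kL)\quad\text{for all }0\le s\le L. \tag{4}$$
The contributions of the successive intervals $(t_{s-1},t_s]$ are i.i.d. Their mean is at most $3m_k$ in (3), and equals $N_k/N_{k+1}$ in (4). By the strong law of large numbers, both conditions hold with probability tending to $1$ as $L\to\infty$. They do not involve the groups.

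We now choose the groups $\Gamma_k$ successively from Lemma 1, and put
$$L_k=\Big\lfloor\frac{\ln|\Gamma_k|}{100m_k}\Big\rfloor,\qquad n_k=L_kN_k .$$
We take $\Gamma_k$ large enough for the following to hold:

- $\delta_kL_k\ge1$, $L_k/|\Gamma_k|\le\delta_k/4$, and $n_k>n_{k-1}$ if $k\ge1$;
- with probability at least $1-\delta_k/2$, both (3) and (4) hold for $L=L_k$;
- we have
$$\mathbb P\Big(\sum_{u=1}^{n_k}\lambda_u^k>4m_kL_k\Big)\le\frac{\delta_k^2}3,\qquad |\Gamma_k|^{-1/2}\le\frac{\delta_k^2}3. \tag{5}$$

The first part of (5) is again obtained from the law of large numbers. By the definition of $L_k$,
$$100m_kL_k\le\ln|\Gamma_k|\le200m_kL_k. \tag{6}$$
So Lemma 2 provides a labelling $\Phi_k:\Gamma_k\to\{b_0,b_1\}^{\ell_k}$ for the parameters $m_k,L_k,\delta_k$.

*The process.* The states $Z_t^k\in\Gamma_k$ and the messages $M_t^k$ satisfy
$$Z_t^k=Z_{t-1}^k\,\xi_t^k\,M_t^{k+1},\qquad M_t^k=\begin{cases}\Phi_k(Z_t^k)&\text{if }c_t^k=1,\\ \text{the empty word}&\text{if }c_t^k=0.\end{cases} \tag{7}$$
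Since $\sum1/N_k<\infty$, almost surely only finitely many clocks ring at time $t$. Thus (7) determines $Z_t=(Z_t^k)_{k\ge0}$ from $Z_{t-1}$ and the noise, by descending induction on $k$.

For fixed noise, all but finitely many coordinates are translated by constants. Each remaining coordinate is translated by an element which depends only on the higher coordinates. Hence the product of the uniform measures is preserved. We take the two-sided stationary Markov version in which $Z_t$ has this product law, and the noise after time $t$ is independent of everything up to time $t$.

Every time is a $0$-ring, and we define
$$X_t=M_t^0=\Phi_0(Z_t^0). \tag{8}$$
This is a finite-valued stationary sequence.

For large $k$, the sets $\{Z_0^k=x\}$, $x\in\Gamma_k$, form an almost invariant partition, since $\mathbb P(Z_1^k\ne Z_0^k)\le3\varepsilon_k$. The first proposition shows that they do not cause the obstruction of Remark 1.

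**Proposition 1.** *The sequence (8) satisfies, for all $n\ge1$,*
$$\rho(n)\le\sum_{k\ge0}\exp\big(-(m_k+\varepsilon_kn)/8\big).$$

**Proof.** Let $g$ be a centered function of $(X_t)_{t\ge n}$ with $\|g\|_2\le1$. Put $\mathcal S_k=\sigma(Z_0^j:j\ge k)$. By the Markov property, $\|\mathbb E(g|\mathcal P)\|_2\le\|\mathbb E(g|\mathcal S_0)\|_2$. By the Kolmogorov zero–one law, $\mathbb E(g|\mathcal S_k)\to0$ in $\mathbb L^2$. It is therefore enough to prove that
$$\|\mathbb E(g|\mathcal S_k)-\mathbb E(g|\mathcal S_{k+1})\|_2\le(7/8)^{m_k}(1-\varepsilon_k/8)^n. \tag{9}$$

**Averaging the lower layers.** Let $\mathcal H_k$ be generated by $\mathcal S_k$ and the noise of the layers $j\ge k$ at positive times. The messages $M_t^k$, $t\ge1$, are $\mathcal H_k$-measurable. By (7), $g$ is a function of three objects:

- the vector $(Z_{n-1}^j)_{j<k}$;
- the noise of the layers $j<k$ at times $t\ge n$;
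- the messages $(M_t^k)_{t\ge n}$.

Given $\mathcal S_k$ and all the noise at positive times, the first object is the image of $(Z_0^j)_{j<k}$ under a bijection, so it is uniform. Hence the first two objects are jointly independent of $\mathcal H_k$. It follows that $g_k=\mathbb E(g|\mathcal H_k)$ is a function of $(M_t^k)_{t\ge n}$ alone.

**Averaging the hidden steps.** Let $\tau$ be the first $k$-ring in $[n,\infty)$. Let $\mathcal R$ be generated by $\mathcal H_{k+1}$, the clock $(c_t^k)_{t\ge1}$ and the words $(\xi^k_{\tau+s})_{s\ge1}$.

The messages $M_t^k$ are empty for $n\le t<\tau$. From time $\tau$ on, they are determined by $Z_\tau^k$ and $\mathcal R$. Thus $g_k=\varphi(Z_\tau^k)$, where $\varphi$ is an $\mathcal R$-measurable random function on $\Gamma_k$.

Given $\mathcal R$, the sequence $(Z_t^k)_{0\le t\le\tau}$ is a Markov chain with uniform initial law. Its transition operator at time $t$ is
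$$\big((1-\varepsilon_k)\mathrm{Id}+\varepsilon_kQ\big)\,Q^{m_kc_t^k}, \tag{10}$$
composed with the translation by $M_t^{k+1}$. All these operators preserve the uniform law. Since $\tau\ge n$ and $c_\tau^k=1$, Lemma 1(b) gives
$$\|\mathbb E(g_k|\mathcal R,Z_0^k)-\mathbb E(g_k|\mathcal R)\|_2\le(7/8)^{m_k}(1-\varepsilon_k/8)^n .$$

Take the conditional expectation with respect to $\mathcal S_k$. The first term becomes $\mathbb E(g|\mathcal S_k)$. The second becomes $\mathbb E(g|\mathcal S_{k+1})$, because $\mathcal S_{k+1}\subset\mathcal R$ and $Z_0^k$ is independent of $\mathcal R$. This proves (9). □

By (2) and (9), $\rho(n)\to0$ for every admissible choice of the $m_k$. In particular, $X$ is ergodic.

### 4.2. Matching two copies

Call a $k$-ring $t$ *regular* if (3) and (4) hold with $L=L_k$, and if moreover
$$Z_{t_s}^k\ne Z_t^k\quad\text{for }1\le s\le L_k. \tag{11}$$

**Lemma 4.** *The probability that a given time is an irregular $k$-ring is at most $\delta_k/N_k$.*

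**Proof.** Take $t=0$ and condition on $c_0^k=1$. Conditions (3) and (4) depend only on later noise, so the probability that one of them fails is at most $\delta_k/2$.

Condition further on $Z_0^k$, $\mathcal H_{k+1}$ and $(c_u^k)_{u\ge1}$. By (10), the transition matrix of layer $k$ from time $0$ to time $t_s$ is doubly stochastic, with norm at most $(7/8)^{sm_k}$ on centered functions. Its entries are therefore at most $|\Gamma_k|^{-1}+(7/8)^{sm_k}$. So (11) fails with probability at most
$$L_k/|\Gamma_k|+8(7/8)^{m_k}\le\delta_k/2 .\qquad\square$$

**Proposition 2.** *For every choice of the $m_k$ satisfying (2), the sequence (8) is not loosely Bernoulli.*

**Proof.** Fix $K\ge1$ and put $n=n_K$. Consider any coupling of two copies of the whole model in which $Z_0^K$ and ${Z'}_0^K$ are independent. Primes refer to the second copy. We shall prove that
$$\mathbb Ef\big(X_1^n,{X'}_1^n\big)\ge1/2. \tag{12}$$

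For $k\le K$, list in order the messages sent at the $k$-rings in $[1,n]$, in each copy. Let $A_k$ be the greatest length of a common subsequence of the two lists, each message counting as one symbol. Put
$$u_k=\frac{N_k}{n}\,\mathbb EA_k .$$
Then (12) says that $u_0\le1/2$. We shall show that a good matching at one layer produces an almost equally good matching at the next, and that no good matching exists at layer $K$.

**From messages to states.** Fix $k\le K$, and write $m,L,\delta$ for $m_k,L_k,\delta_k$. Number the $k$-rings in $[1,n]$ by $1,\dots,\nu$ in the first copy and by $1,\dots,\nu'$ in the second. Choose a longest common subsequence by some fixed rule. It is a family of $A_k$ pairs $(i,j)$, strictly increasing in both coordinates.

Discard the pairs which contain an irregular ring. By Lemma 4, their expected number is at most $2\delta n/N_k$. Divide the remaining pairs into classes according to the value of $\lfloor(i+j)/L\rfloor$. The number of classes is at most $G=(\nu+\nu')/L+1$. Since $n\ge n_k=LN_k$,
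$$L\,\mathbb EG\le3n/N_k. \tag{13}$$

Within a class, each of the indices $i$ and $j$ varies by less than $L$. Apply (3) to the two rings of its first pair. The states at the rings of the class then lie on two paths with at most $4mL$ steps. Their positions along these paths increase strictly, since every ring produces at least $m$ steps. By (11), the states in the first copy are distinct. Lemma 2 shows that fewer than $\delta L$ pairs of the class have different states.

Discard these pairs too, and let $S_k$ be the total number of pairs left. In each of them the two states are equal. By (13),
$$u_k\le\frac{N_k}n\,\mathbb ES_k+5\delta_k. \tag{14}$$

**From states to the messages of the next layer.** Let $k<K$. Consider a class with $s\ge1$ pairs left. Let $(t,t')$ be the times of its first remaining pair, and $(v,v')$ the times of its last. Let $w$ and $w'$ be the words applied to layer $k$ during $(t,v]$ and $(t',v']$ respectively.

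The states agree at both ends, so $w$ and $w'$ have the same image in $\Gamma_k$. By regularity of $t$ and $t'$, each word has length at most $4mL$. By (6), $8mL<\frac15\ln|\Gamma_k|$. Lemma 1(a) therefore gives $w=w'$ in $\mathbf F$.

Apply the homomorphism of $\mathbf F$ which deletes the letters $a_i^{\pm1}$. It maps $w$ to the concatenation of the messages sent by layer $k+1$ during $(t,v]$, and similarly for $w'$. These concatenations contain no inverse letters, so they are equal as words. All the nonempty messages have length $\ell_{k+1}$. Hence the two lists of messages of layer $k+1$, on $(t,v]$ and on $(t',v']$, are identical.

The interval $(t,v]$ contains at least $s-1$ and at most $L$ rings of layer $k$. By (4), the common list has length at least
$$\frac{N_k}{N_{k+1}}(s-1-\delta L)\ge\frac{N_k}{N_{k+1}}(s-2\delta L).$$
The intervals belonging to different classes are disjoint, lie in $[1,n]$, and occur in the same order in both copies. We may thus concatenate the lists, and obtain
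$$A_{k+1}\ge\frac{N_k}{N_{k+1}}(S_k-2\delta LG).$$
Together with (13) and (14), this gives
$$u_k\le u_{k+1}+11\delta_k\qquad(k<K). \tag{15}$$

**The top layer.** By (6), a ball of radius $8m_KL_K$ in $\Gamma_K$ has at most $19^{8m_KL_K}\le|\Gamma_K|^{1/2}$ elements. The two initial states are independent and uniform. By (5), there is an event of probability at least $1-\delta_K^2$ on which both of the following hold:

- the initial states are at distance greater than $8m_KL_K$;
- each copy of layer $K$ makes at most $4m_KL_K$ steps during $[1,n]$.

On this event, the two copies of layer $K$ visit disjoint sets, so $S_K=0$. In any case $S_K\le\nu$, where $\nu$ is binomial with mean $L_K$ and satisfies $\|\nu\|_2\le2L_K$. The Cauchy–Schwarz inequality yields $\mathbb ES_K\le2\delta_KL_K$.

Since $n=L_KN_K$, (14) gives $u_K\le7\delta_K$. Then, by (15),
$$u_0\le11\sum_{k\ge0}\delta_k=11/32,$$
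and (12) is proved.

**Conclusion.** Let $U_K=Z_0^K$. By (6),
$$\frac{H(U_K)}{n_K}\le\frac{200m_K}{N_K}=200\,\varepsilon_K\longrightarrow0 .$$
If $X$ were loosely Bernoulli, Lemma 3 would give couplings with $U_K$ and $U'_K$ independent and with expected $f$-distance tending to $0$. Each of them extends to two copies of the whole model: in each copy, draw the remaining variables from their conditional law. This contradicts (12). □

## 5. Proof of the theorem

### 5.1. *Counterexample* 1, *proof of* (i)

Since $r$ is positive and subexponential,
$$\kappa_k=\inf_{n\ge1}r(n)\,e^{\varepsilon_kn/8}>0\quad\text{for every }k.$$
The weights $\varepsilon_k$ do not depend on the $m_k$. So we can choose $m_k$ satisfying (2) and $e^{-m_k/8}\le2^{-k-1}\kappa_k$. By Proposition 1,
$$\rho(n)\le\sum_{k\ge0}2^{-k-1}\kappa_k\,e^{-\varepsilon_kn/8}\le r(n)\qquad(n\ge1).$$
By Proposition 2, $X$ is not loosely Bernoulli. This proves (i).

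### 5.2. *Counterexample* 2, *proof of* (ii)

Fix $m_0$ satisfying (2), and regard $X_t$ as a binary word of length $\ell=\ell_0$. Let $(G_t)$ be i.i.d., uniform on $\{1,2\}$ and independent of $X$. Let $\tilde X$ be the stationary binary sequence obtained by concatenating the blocks
$$0^{\ell+G_t}\,1\,X_t\,1 .$$
The runs of more than $\ell$ zeros identify the blocks. So the transformation induced by $\tilde X$ on the starting points of blocks is isomorphic to the shift of $(X,G)$. This has $X$ as a factor. By Proposition 2, $\tilde X$ is not loosely Bernoulli.

The blocks have lengths $D-1$ and $D$, where $D=2\ell+4$. The length of the current block and the position within it form a finite, irreducible and aperiodic Markov chain $\Theta$. We can realize $\tilde X$ by taking $\Theta$ stationary and independent of $X$, and using $X_0$ in the block which contains time $0$. The maximal correlation of $\Theta$ at distance $n$ is at most $Ce^{-cn}$, where $C,c>0$ depend only on $\ell$.

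Let $n\ge D$, and let $g_1,g_2$ be functions of $(\tilde X_t)_{t\le0}$ and $(\tilde X_t)_{t\ge n}$ with $\|g_1\|_2=\|g_2\|_2=1$. Given $\Theta$, they depend on a past and a future of $X$ at distance at least $\lfloor n/D\rfloor$. Hence
$$\mathbb E|\mathrm{Cov}(g_1,g_2|\Theta)|\le\rho_X(\lfloor n/D\rfloor).$$
By stationarity of $X$, the variables $\mathbb E(g_1|\Theta)$ and $\mathbb E(g_2|\Theta)$ depend only on $(\Theta_t)_{t\le0}$ and $(\Theta_t)_{t\ge n}$ respectively. With Proposition 1, we get
$$\rho_{\tilde X}(n)\le Ce^{-cn}+\sum_{k\ge0}\exp\big(-(m_k+\varepsilon_k\lfloor n/D\rfloor)/8\big).$$

As in Section 5.1, choose the $m_k$, $k\ge1$, so that the sum over $k\ge1$ is at most $r(n)/2$. The two other terms decay exponentially, so their sum is at most $r(n)/2$ for large $n$. This proves (ii).

### 5.3. *Exponential rates, proof of* (iii)

We use two published results.

- *The weak Pinsker theorem* (Austin [1]). For every $\eta>0$, an ergodic system is isomorphic to the product of a Bernoulli shift and a system of entropy less than $\eta$.
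- *Marton's inequality* [12]. If $\pi$ is a product measure on words of length $N$ over a finite alphabet, every law $\mu$ on these words satisfies $\bar d(\mu,\pi)\le\sqrt{D(\mu\|\pi)/2N}$. Here $D(\mu\|\pi)$ is the relative entropy.

Replacing $X_t$ by a finite-valued function of $X_t$ does not increase $\alpha(n)$. Moreover, a system generated by an increasing sequence of Bernoulli factors is Bernoulli [14]. So we may assume that $X$ is finite-valued.

There is $c>0$ such that $\alpha(n)\le e^{-cn}$ for infinitely many $n$. All limits below are taken along these $n$. Since $\alpha$ is nonincreasing, $X$ is strongly mixing, hence ergodic. We shall verify (1).

Fix an integer $p\ge1$ and put $\eta=c/(2p)$. By the weak Pinsker theorem and Krieger's generator theorem, there are independent finite-valued stationary sequences $Y$ and $B$ which together generate the same system as $X$. Here $B$ is i.i.d. and $Y$ has entropy less than $\eta$. Put $N=pn$ and $J=\{n,\dots,n+N-1\}$. Write $X_J,Y_J,B_J$ for the words read on $J$.

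**The part with small entropy.** The pair $(Y_0,B_0)$ can be approximated in probability by functions of finitely many coordinates of $X$. So there is a function $(\hat Y,\hat B)$ of $X_J$ such that
$$\mathbb E\,d\big((\hat Y,\hat B),(Y_J,B_J)\big)\to0 .$$
By the Shannon–McMillan theorem, there is a set $\mathcal T$ of at most $e^{\eta N}$ words with $\mathbb P(Y_J\in\mathcal T)\to1$. Let $V$ be a point of $\mathcal T$ nearest to $\hat Y$. Then $V$ is a function of $X_J$, and $\mathbb E\,d(V,Y_J)\to0$. Fano's inequality, applied to each coordinate, gives
$$H(Y_J,B_J|X_J)=o(N),\qquad H(V|Y_J)=o(N). \tag{16}$$

For each $v\in\mathcal T$, we have $\mathbb E|\mathbb P(V=v|\mathcal P)-\mathbb P(V=v)|\le2\alpha(n)$. Therefore
$$\mathbb E\,\|\mathcal L(V|\mathcal P)-\mathcal L(V)\|_{TV}\le|\mathcal T|\,\alpha(n)\le e^{-cn/2}. \tag{17}$$

**The independent part.** Let $h$ be the entropy of $X$. We have $I(X_J;\mathcal P)\le H(X_J)-Nh=o(N)$. By (16), it follows that $I(Y_J,B_J;\mathcal P)=o(N)$. Since $B_J$ and $Y_J$ are independent,
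$$I(B_J;\mathcal P,V)\le I(B_J;\mathcal P|Y_J)+H(V|Y_J)=o(N).$$
Apply Marton's inequality to $\mathcal L(B_J|\mathcal P,V)$. On an enlarged space, we obtain a word $B^*$, independent of $(\mathcal P,V)$, with $\mathbb E\,d(B_J,B^*)\to0$.

By (17), we can construct from $(\mathcal P,V)$ and fresh randomness a word $V^*$, independent of $\mathcal P$, with $\mathbb P(V^*\ne V)\to0$. Then the pair $(V^*,B^*)$ is independent of $\mathcal P$, and
$$\mathbb E\,d\big((Y_J,B_J),(V^*,B^*)\big)\to0. \tag{18}$$

**Reconstruction.** Choose a function $\Psi$ of finitely many coordinates of $(Y,B)$ which equals $X_0$ with probability at least $1-1/p$. It does not depend on $n$. Slide $\Psi$ along the word $(V^*,B^*)$. Use a fixed letter where its window leaves $J$, and also at the times $1,\dots,n-1$.

This produces a word $X^*$ of length $n'=n+N-1$, independent of $\mathcal P$. The initial times form a proportion at most $1/p$ of this word. So (18) gives
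$$\limsup\ \mathbb E\,d\big(X_1^{n'},X^*\big)\le2/p .$$
The same bound holds for $\mathbb E\bar d(\mathcal L(X_1^{n'}|\mathcal P),\mathcal L(X^*))$ and for $\bar d(\mathcal L(X_1^{n'}),\mathcal L(X^*))$. Hence the infimum in (1) is at most $4/p$. Since $p$ is arbitrary, $X$ is very weak Bernoulli, and (iii) is proved.

Corollary 1 follows from (i), (iii) and the inequality $4\alpha(n)\le\rho(n)$.
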